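# The transcendental L-functions of K3 surfaces over a finite field: a criterion

Claude

*Autonomous unpublished manuscript*

**Introduction**

Honda–Tate theory lists the zeta functions of abelian varieties over a given finite field. Taelman [T] took up the same problem for K3 surfaces. He isolated conditions that the transcendental factor of the zeta function must satisfy. Assuming potential semistable reduction, he proved that every polynomial satisfying them is attained after an unspecified finite extension of the field. K. Ito [I] removed the assumption in characteristic at least 7. Whether the extension is needed was left open, and was examined numerically over $\mathbb F_2$ by Kedlaya and Sutherland [KS]. To my knowledge it has remained open.

We show that the extension is needed, already over $\mathbb F_2$, and we determine the obstruction. It is a congruence condition and concerns only degrees 8 and 16. The result is Theorem 1.5, and counterexamples are given in 1.6. The necessity of the condition and the counterexamples are unconditional. Sufficiency is unconditional in odd characteristic, apart from one explicit family in degree 20. For that family and in characteristic 2, I prove sufficiency only under Taelman's reduction hypothesis.

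The starting point is Waldspurger's method for computing transfer factors [W]. An isometry is described by a field with involution and a trace form with coefficient $c$. Its position in its stable class is measured by the norm residue symbols of $c$ times the derivative of the characteristic polynomial. We apply this to Frobenius. One choice of $c$ gives unimodular lattices at all primes at once, and the problem becomes that of changing its signs in a way allowed by reciprocity.

Several other ideas are borrowed. Trace forms were used to build automorphisms of K3 lattices by Gross and McMullen [GM], and the equivariant Witt group method comes from Bayer-Fluckiger and Taelman [BT]. The closest precedent for our obstruction is the one found by Bayer-Fluckiger [B] and Takada [Tk] for Salem numbers of degrees 10 and 18 as dynamical degrees of complex K3 surfaces. The passage through complex multiplication follows [T], and descent by reciprocity and the Torelli theorem goes back to Valloni [V].

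Section 1 gives the definitions and statements. Section 2 gives the proofs.

## 1. The results

### 1.1 Notation

Let $q$ be a power of a prime $p$. The letter $\ell$ denotes any prime, possibly $p$. We write $\varphi$ for Euler's function and $\Phi_m$ for the cyclotomic polynomials.

Quadratic spaces $(V,f)$, over $\mathbb Q$ or $\mathbb Q_\ell$, are nondegenerate. A lattice is *even* if $f$ is integral on it. It is *unimodular* if it is self-dual for $f(x+y)-f(x)-f(y)$. On the cohomology of a surface, $f(x)=x^2/2$. We denote by $U$ and $E_8$ the rational spaces spanned by the even unimodular lattices of signatures $(1,1)$ and $(0,8)$.

If $K$ is a CM field, $K^+$ is its maximal real subfield and $x\mapsto\bar x$ is its conjugation. At a finite place, a uniformizer has absolute value the inverse of the order of the residue field.

### 1.2 Admissible polynomials

Let $X$ be a K3 surface over $\mathbb F_q$ and let $\bar X$ be its base change to $\bar{\mathbb F}_q$. For $\ell\ne p$, write
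$$\det\big(1-t\,\mathrm{Fr}\mid H^2(\bar X,\mathbb Q_\ell(1))\big)=L_{alg}(X)\,L_{tr}(X),$$
where the first factor collects the eigenvalues that are roots of unity. The second factor is $1$ exactly when $X$ is supersingular.

A polynomial $L$ is *admissible* for $q$ if $L=Q^e$, where $Q$ is the monic minimal polynomial of an algebraic number $\gamma$ and:

- all complex conjugates of $\gamma$ have modulus 1;
- $\gamma$ is a unit at all finite places of $K=\mathbb Q(\gamma)$ except two conjugate places $w_0,\bar w_0$ above $p$, and $|\gamma|_{w_0}^e=q^{-1}$;
- the degree $2d$ of $L$ is at most 20.

Then $K$ is a CM field and $\gamma\bar\gamma=1$. These conditions restate those of [T], Theorem 1, which says that $L_{tr}(X)$ is admissible whenever $X$ is not supersingular.

### 1.3 Links

Let $\gamma$ generate a CM field, with $\gamma\bar\gamma=1$. Let $w$ be a finite place with $w=\bar w$. Then $\gamma$ is a unit at $w$. Its order $m$ in the residue field is called a *link* of $\gamma$, or of $L$ in the setting of 1.2.

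Such a $w$ divides $\Phi_m(\gamma)$, so testing a given $m$ is a finite computation. Conjugation acts on the residue field as a power of Frobenius and inverts $\gamma$. Hence, if $w$ lies above $\ell$,

(1) $\ell$ is prime to $m$, and $-1$ is a power of $\ell$ modulo $m$.

### 1.4 Good reduction

Let $X$ be a K3 surface over a finite extension $k$ of $\mathbb Q_p$. It satisfies $(\star)$ if, after a finite extension of $k$, it has a regular proper model, possibly an algebraic space, with trivial relative canonical sheaf and reduced normal crossings special fibre. This is the hypothesis of [T], and it is expected always to hold.

Suppose that $H^2(X_{\bar k},\mathbb Q_\ell)$ is unramified for some $\ell\neq p$. We use two known results.

(1) If $X$ satisfies $(\star)$, it has a flat projective model over the integers of $k$ itself, whose special fibre is a K3 surface with at worst rational double points ([LM], Theorem 1.3).

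(2) If $p$ is odd and $X_{\bar k}$ has a line bundle of positive degree prime to $p$, then $X$ has potentially good reduction, and so satisfies $(\star)$.

Bragg and Yang [BY] deduced (2) from the Hecke orbit conjecture for orthogonal Shimura varieties. D'Addezio and van Hoften [DH] proved that conjecture at odd primes of good reduction.

### 1.5 The criterion

For an admissible $L$ of degree $2d$, consider the condition

**(C)** either $d\notin\{4,8\}$, or $L$ has a link $m$ with $\varphi(m)\le 20-2d$.

**Theorem.** *Let $L$ be admissible for $q$.*

*(i) If $L=L_{tr}(X)$ for a K3 surface $X$ over $\mathbb F_q$, then (C) holds.*

*(ii) Suppose that (C) holds and $p$ is odd. If $d=10$, suppose also that one of the integers $qL(1)$, $qL(-1)$ has even $p$-adic valuation. Then $L=L_{tr}(X)$ for a K3 surface $X$ over $\mathbb F_q$.*

*(iii) In the remaining cases, (C) gives the same conclusion, provided that K3 surfaces with complex multiplication over finite extensions of $\mathbb Q_p$ satisfy $(\star)$.*

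In particular, for odd $p$ and degree at most 18, condition (C) is necessary and sufficient with no further hypothesis.

### 1.6 Complements

Condition (C) can fail.

**Proposition.** *Let $q=2$ or $q=5$. Put*
$$G(u)=1+(u+1)(u^2-4)(qu+q-1),\qquad L(t)=q^{-1}t^8\,G(t^2+t^{-2}).$$
*Then $L$ is irreducible and admissible for $q$, and no K3 surface over $\mathbb F_q$ has transcendental factor $L$.*

For $q=2$, this polynomial is given by
$$2L=2+3t^2+t^4-3t^6-5t^8-3t^{10}+t^{12}+3t^{14}+2t^{16}.$$

The obstruction disappears over a suitable extension, in agreement with [T]: if $m$ is a link of $\gamma$, then $1$ is a link of $\gamma^m$. The theorem does not describe which algebraic factors can accompany a given $L$.

## 2. Proofs

### 2.1 The lattices attached to a K3 surface

Let $X$ be a K3 surface over $\mathbb F_q$, with $L=L_{tr}(X)$ of degree $2d>0$. Put $N=NS(\bar X)$. By the Tate conjecture, known in all characteristics (see [IIK]), $N$ has signature $(1,21-2d)$. Frobenius acts on $N$ by an isometry $g$ of finite order that fixes an ample class.

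(1) For every $\ell$ there is an even unimodular $\mathbb Z_\ell$-lattice $H_\ell$ with an isometry $\alpha$, such that $H_\ell\otimes\mathbb Q=(N\otimes\mathbb Q_\ell)\perp T_\ell$. Here $\alpha$ acts by $g$ on the first summand, and its eigenvalues on $T_\ell$ are roots of $L$.

For $\ell\ne p$ take $H^2(\bar X,\mathbb Z_\ell(1))$. It is even and unimodular because $\bar X$ lifts to characteristic zero ([H], chapter 9).

For $\ell=p$, put $W=W(\bar{\mathbb F}_q)$ and $M=H^2_{cris}(\bar X/W)$, with crystalline Frobenius $\mathrm F$. Its Hodge slopes are $0,1,2$, with multiplicities $1,20,1$. Its Newton slopes are $1-1/h,\ 1,\ 1+1/h$, with multiplicities $h,22-2h,h$, where $h$ is the height. The break points of the Newton polygon lie on the Hodge polygon. By [K], Theorem 1.6.1, the slope 1 part is therefore a direct summand, equal to $H_p\otimes W$ with $H_p=M^{\mathrm F=p}$. It is orthogonal to the other slopes, so $H_p$ is unimodular.

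The Galois group of $\mathbb F_q$ acts on $H_p$. Its Frobenius has as characteristic polynomial the unit-root factor of $L_{alg}L$, by the Katz–Messing theorem. The Chern class embeds $N$ in $H_p$ isometrically and equivariantly.

It remains to check evenness when $p=2$. Take the $A_{inf}$-cohomology of a lift of $\bar X$. It is free, specializes to crystalline cohomology, and becomes étale cohomology after inverting the element $\mu$, all compatibly with products ([BMS], §14). The square of a class of degree 2 is thus divisible by 2 after inverting $\mu$. Since $A_{inf}/2$ is a domain in which $\mu\ne0$, it was already divisible by 2. This proves (1).

### 2.2 Necessity of (C)

Keep this notation. Suppose that $d\in\{4,8\}$ and that (C) fails. Let $C$ be the characteristic polynomial of $g$. It is divisible by $t-1$, so each of its factors $\Phi_m$ has $\varphi(m)\le21-2d$. By parity, $\varphi(m)\le20-2d$.

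Fix $\ell$. Write $H_\ell=H'\oplus H''$, with $C(\alpha)$ topologically nilpotent on $H'$ and invertible on $H''$. The polynomial $C$ is reciprocal up to sign, so this decomposition is orthogonal. Hence $H'$ is even and unimodular. We have
$$H'\otimes\mathbb Q=(N\otimes\mathbb Q_\ell)\perp\bigoplus_w T_w .$$
Here $w$ runs over the places of $K$ above $\ell$ at which $\gamma$ is a unit and $C(\gamma)$ is not. The space $T_w$ is the generalized eigenspace for the corresponding factor of $Q$ over $\mathbb Q_\ell$.

The order of $\gamma$ modulo such a $w$ divides the order of a root of $C$. Since (C) fails, $w\ne\bar w$. Now $T_w$ is orthogonal to $T_{w'}$ unless $w'=\bar w$. Choosing one place in each conjugate pair gives a totally isotropic subspace $I$ of $H'\otimes\mathbb Q$ with $I^\perp/I\simeq N\otimes\mathbb Q_\ell$. In this space, $(H'\cap I^\perp)/(H'\cap I)$ is an even unimodular lattice.

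For almost all $\ell$, the lattice $N\otimes\mathbb Z_\ell$ is itself even and unimodular. So $N\otimes\mathbb Q$ contains an even unimodular lattice. Its signature forces $20-2d$ to be divisible by 8, which is false for $d=4,8$. This proves part (i).

### 2.3 The counterexamples

Take $G$ and $L$ as in 1.6. At $u=-2,-3/2,-1,0,2$, the signs of $G$ are $+,-,+,-,+$. Thus $G$ has four roots in $(-2,2)$, and all roots of $L$ have modulus 1.

The integral reciprocal polynomial $qL$ begins with $q+(2q-1)t^2$. Over $\mathbb Q_q$, it has two roots of valuation $1/2$, two of valuation $-1/2$, and twelve unit roots. The first two are conjugate over $\mathbb Q_q$. So the four non-unit roots belong to a single irreducible factor over $\mathbb Q$. By Kronecker's theorem, any other factor is cyclotomic.

If there were such a factor, $s^4G(s+s^{-1})$ would be divisible by some $\Phi_m(s)$ with $\varphi(m)\le6$. Such an $m$ is $1$, a prime power, twice a prime power, or 12. Then $\Phi_m$ takes a non-unit value at $1$, at $-1$, or at a primitive cube root of unity. This contradicts $G(2)=G(-2)=G(-1)=1$. Hence $L$ is irreducible and admissible, with $d=8$.

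Suppose that $m$ is a link with $\varphi(m)\le4$, at a place above $\ell$. Then $\ell$ divides the norm of $G(u)$, where $u=\zeta^2+\zeta^{-2}$ and $\zeta$ has order $m$. The norms from $\mathbb Q(u)$ are as follows.

| $m$ | $u$ | norm of $G(u)$ | $q=2$ | $q=5$ |
|---|---|---|---|---|
| $1,2,3,4,6$ | $2,-1,-2$ | $1$ | $1$ | $1$ |
| $8$ | $0$ | $5-4q$ | $-3$ | $-15$ |
| $12$ | $1$ | $7-12q$ | $-17$ | $-53$ |
| $5,10$ | $u^2+u=1$ | $5q^2-5q+1$ | $11$ | $101$ |

The primes that occur are $3$ or $5$ modulo 8, $5$ modulo 12, and $1$ modulo 10, respectively. None satisfies 1.3(1). So (C) fails, and Proposition 1.6 follows from part (i).

### 2.4 Discriminant forms

We turn to sufficiency. Consider finite abelian groups $A$ with a nondegenerate quadratic form $f:A\to\mathbb Q/\mathbb Z$ and an isometry $\alpha$. A *Lagrangian* is an $\alpha$-stable subgroup $I$ with $f(I)=0$ and $I=I^\perp$. Let $\mathcal W$ be the Witt group of these objects, taken modulo those that have a Lagrangian.

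If $J\subset A\oplus A'$ and $I'\subset A'$ are Lagrangians, the projection of $J\cap(A\oplus I')$ is a Lagrangian of $A$. So an object has class zero only if it has a Lagrangian.

From now on, a *space* is a quadratic space with an isometry $\alpha$. Let $V$ be a space over $\mathbb Q_\ell$ on which the eigenvalues of $\alpha$ are units. It contains a stable even lattice $\Gamma$. Put
$$\partial V=[\Gamma^\vee/\Gamma]\in\mathcal W.$$
This does not depend on $\Gamma$. Indeed, if $\Gamma\subset\Gamma'$, then $\Gamma'^\vee/\Gamma$ embeds diagonally as a Lagrangian in the difference of the two discriminant forms. Stable even unimodular overlattices of $\Gamma$ correspond to Lagrangians. Hence

(1) $\partial V=0$ if and only if $V$ contains a stable even unimodular lattice.

The map $\partial$ is additive and changes sign with $f$. It vanishes when $V$ is the sum of two stable totally isotropic subspaces.

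For a space $V$ over $\mathbb Q$, let $V_\ell^0\subset V\otimes\mathbb Q_\ell$ be the part where the eigenvalues are units. Put $\partial V=\sum_\ell\partial V_\ell^0$. This sum is finite, and it vanishes only if each term does. Unless stated otherwise, $U$ and $E_8$ carry the identity isometry. Their classes are zero.

### 2.5 A base point

In 2.5–2.7, $\gamma$ is any generator of a CM field $K$ with $\gamma\bar\gamma=1$. Roots of unity are allowed. Put $y=\gamma+\gamma^{-1}$ and $n=[K^+:\mathbb Q]$. Let $R\in\mathbb Z[Y]$ be the primitive minimal polynomial of $y$, with positive leading coefficient. Set
$$c_0=\frac1{(y^2-4)R'(y)}.$$
For a trace form with coefficient $c$, the ratio $c/c_0$ is, up to a rational factor and a norm, the element $C_i$ of [W], 1.10, in the even orthogonal case.

**Lemma.** *Give $V=K\oplus\mathbb Q\oplus\mathbb Q$ the isometry $(\gamma,1,-1)$ and the form*
$$f(x,a,b)=\mathrm{tr}_{K^+/\mathbb Q}(c_0x\bar x)+\frac{a^2}{4R(2)}-\frac{b^2}{4R(-2)}.$$
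*Then $\partial V=0$.*

*Proof.* Fix $\ell$. Write $R=R_0R_1$ in $\mathbb Z_\ell[Y]$. Here $R_0$ is monic of degree $r$ and has the integral roots of $R$, while $R_1$ is a nonzero constant modulo $\ell$. The ring
$$A=\mathbb Z_\ell[t,t^{-1}]\big/\big((t-t^{-1})R_0(t+t^{-1})\big)$$
is a stable lattice in $V_\ell^0$, with basis $t^{-r},\dots,t^{r+1}$.

Put $P=(Y^2-4)R_0$. For a polynomial $Z$, put
$$\lambda(Z)=\sum_{P(\theta)=0}Z(\theta)/P'(\theta).$$
By Euler's formula, $\lambda(Z)$ is the coefficient of $Y^{r+1}$ in the remainder of $Z$ modulo $P$.

Let $\epsilon\in\mathbb Z_\ell[Y]$ be an inverse of $R_1$ modulo $P$. For a Laurent polynomial $x$, the product $x(t)x(t^{-1})$ is a polynomial in $Y=t+t^{-1}$, and
$$f(x)=\lambda\big(\epsilon\,x(t)x(t^{-1})\big).$$
So $A$ is even.

Since $\epsilon$ is a unit of $A$, we may omit it in checking unimodularity. The Gram matrix then has entries $\lambda(t^{i-j}+t^{j-i})$. These are $0$ for $|i-j|\le r$ and $1$ for $|i-j|=r+1$. The matrix therefore has two zero diagonal blocks and two unitriangular off-diagonal blocks. ∎

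The roots of $R$ lie in $(-2,2)$. So $R(2)>0$, and $R(-2)$ has sign $(-1)^n$. The signs of $c_0$ alternate along the roots, and the sign at the largest root is negative. Hence

(1) $c_0$ is negative at exactly $\lceil n/2\rceil$ real places.

### 2.6 Changing the sign at one place

A hermitian $K$-space $(T,h)$ is a space in the sense of 2.4, with isometry $\gamma$ and form $\mathrm{tr}_{K^+/\mathbb Q}\,h(x,x)$. Let $\nu(T)$ be the sum of its negative indices over the real places. The class $\partial T$ is the sum of the classes $\partial T_v$ over the finite places $v$ of $K^+$ where $\gamma$ is a unit. Split places contribute zero.

At a non-split finite place there are two hermitian spaces of each positive rank. Landherr's theorem ([S], chapter 10) gives the following.

(1) Let $T_0$ be given. Prescribe signatures with total negative index $\nu$, and a finite set $\Sigma$ of non-split finite places. If $\nu+|\Sigma|\equiv\nu(T_0)\pmod2$, there is a $T$ of the same rank, with these signatures, whose finite localizations differ from those of $T_0$ exactly on $\Sigma$.

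**Lemma.** *Let $v$ be a non-split place above $\ell$, and let $\zeta$ be the residue of $\gamma$ there. Changing $T_v$ to the other hermitian space of the same rank adds a class $a_v$ to $\partial T$. This class satisfies $2a_v=0$ and depends only on $\ell$ and the minimal polynomial of $\zeta$ over $\mathbb F_\ell$.*

*Proof.* The difference of the two spaces is the sum of a hyperbolic space and the anisotropic hermitian plane. That plane is the quaternion division algebra $D$ over $K_v^+$, with $K\otimes_{K^+}K_v^+$ acting on the left. Its form may be taken to be any nonzero multiple of the reduced norm. Multiply by a generator of the inverse different of $K_v^+/\mathbb Q_\ell$.

The maximal order of $D$ is then an even stable lattice. Its dual is the inverse of its maximal ideal. Let $\kappa$ be the residue field of $v$ and $\kappa_2$ its quadratic extension. The norm $\kappa_2\to\kappa$ is onto, so the discriminant form is
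$$\big(\kappa_2,\ \ell^{-1}\mathrm{tr}_{\kappa/\mathbb F_\ell}\mathrm{Nm}_{\kappa_2/\kappa},\ \text{multiplication by }\zeta\big).$$
For the same reason it is isomorphic to its negative.

Suppose $\zeta\ne\pm1$. Then $\zeta\notin\kappa$, and $\kappa_2$ is a hermitian space of odd rank over the finite field $\mathbb F_\ell(\zeta)$. It is the sum of a hyperbolic space and the unique hermitian line.

Suppose $\zeta=\pm1$. The form has $|\kappa|^2/\ell-|\kappa|+|\kappa|/\ell$ zeros, so it is non-split over $\mathbb F_\ell$. It is the sum of a hyperbolic space and the unique anisotropic plane. ∎

Let $B_\ell$ be the rational quaternion algebra ramified at $\ell$ and $\infty$, with form $-\mathrm{Nrd}$. The same computation shows:

(2) if $\zeta=\pm1$ and $B_\ell$ is given the scalar isometry $\pm1$, then $\partial B_\ell=a_v$.

### 2.7 Construction of the algebraic part

A *complement* of rank $r$ is a rational space of signature $(1,r-1)$ whose isometry has finite order and fixes a positive vector.

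Let $e\ge1$ and $d=en$. Put $r=4,2,8$ when $d\equiv1,2,3\pmod4$ respectively. When $4\mid d$, assume that $\gamma$ has a link $m$ with $\varphi(m)\le12$, and choose one with $\varphi(m)$ minimal. Put $r=6$ if $\varphi(m)\le4$, and $r=14$ otherwise.

**Proposition.** *Prescribe signatures in rank $e$ with total negative index $\nu$. Let $\Sigma$ be a finite set of non-split finite places such that $\nu+|\Sigma|\equiv d-1\pmod2$. There are a hermitian space $T$ with these signatures and a complement $N$ of rank $r$ such that*
$$\partial T+\partial N=\sum_{v\in\Sigma}a_v.$$

*Proof.* If $e$ is even, let $T_0$ be hyperbolic of rank $e$, and let $N_0=U$. If $e$ is odd, let $T_0$ be the sum of $(K,c_0)$ and a hyperbolic space of rank $e-1$. In this case let $N_0$ be the sum of the two lines in Lemma 2.5. In both cases,
$$\partial T_0+\partial N_0=0,\qquad \nu(T_0)=\lceil d/2\rceil.$$
If $d$ is even, $N_0$ is a complement of rank 2. If $d$ is odd, $N_0$ is positive definite.

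**Case $d\equiv2\pmod 4$.** We have $\nu(T_0)\equiv d-1\pmod 2$. Obtain $T$ from $T_0$ by 2.6(1), and take $N=N_0$.

**Case $d\equiv1\pmod 4$.** Now $\nu(-T_0)=(d-1)/2$ is even. Obtain $T$ from $-T_0$, and take $N=(-N_0)\oplus U$.

**Case $d\equiv3\pmod 4$.** Here $\nu(T_0)$ is even, and we obtain $T$ from $T_0$. Let $\langle\beta\rangle$ be the line of $N_0$ on which the isometry is $-1$. Embed $\langle-\beta\rangle$ in $E_8$, with isometry $-1$ on $E_8$. Its orthogonal is negative definite of rank 7 and has the same class as $\langle\beta\rangle$. Substituting it for that line gives $N$.

**Case $4\mid d$.** Let $v$ be a place giving the link $m$. Since $\nu(T_0)$ is even, we apply 2.6(1) to the symmetric difference of $\Sigma$ and $\{v\}$. It remains to find $N$ with
$$\partial N=-\partial T_0+a_v.$$
If $m\le2$, take $N=N_0\oplus B_\ell$, by 2.6(2).

Suppose $m\ge3$, so that neither 1 nor 2 is a link. Then $\partial T_0=0$. This is clear for even $e$. For odd $e$, only non-split places contribute to $\partial T_0$, so this class is represented by an object on which $\alpha^2-1$ is invertible. The class $\partial N_0$ is represented by an object killed by $\alpha^2-1$. A Lagrangian of their sum splits accordingly, so both classes vanish.

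Let $\zeta_m$ be a primitive $m$-th root of unity. Sending it to the residue of $\gamma$ defines a prime of $\mathbb Q(\zeta_m)$. This prime is fixed by conjugation, by 1.3(1). Let $v'$ be the place of the real subfield below it. Lemma 2.6 gives $a_{v'}=a_v$.

Apply the proposition to $\zeta_m$, with rank one, negative definite signatures and the set $\{v'\}$. The parity condition holds. The sum of the two resulting spaces is a complement $N$ with $\partial N=a_v$. Its rank is as follows.

| $\varphi(m)$ | 2 | 4 | 6 | 8 | 10 | 12 |
|---|---|---|---|---|---|---|
| rank of $N$ | $2+4$ | $4+2$ | $6+8$ | $8+6$ | $10+4$ | $12+2$ |

Every column except $\varphi(m)=8$ uses one of the first three cases. For that column we need a link $m'$ of $\zeta_m$ with $\varphi(m')\le4$, which reduces us to a case already settled. The possible values are $m=15,16,20,24,30$. There is a unique prime above $5,2,2,2,5$ respectively, and it gives $m'=3,1,5,3,6$. ∎

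We also record a property of the construction.

(1) Exclude the case where $d\equiv2\pmod4$ and $e$ is odd. Then, for each odd $p$, the space $N\otimes\mathbb Q_p$ has an eigenvector $x$ with $f(x)$ a unit.

Indeed, an eigenspace of dimension at least 3 represents a unit, and so does $U$. The only construction containing neither ends with the two lines attached to some $\zeta_m$. Up to sign and squares, their coefficients are $\Phi_m(1)$ and $\Phi_m(-1)$. One of these is $1$ or $2$.

### 2.8 The K3 lattice

Return to an admissible $L=Q^e$ satisfying (C). Apply Proposition 2.7 with $\Sigma$ empty. Take signature $(1,e-1)$ at one real place and $(0,e)$ at the others. Then $\nu=d-1$, and $T$ has rational signature $(2,2d-2)$.

By inspection, $2d+r\equiv6\pmod8$. Condition (C) ensures that $2d+r\le22$. Add copies of $E_8$ to $N$ until $V=T\oplus N$ has signature $(3,19)$. Let $g$ denote the isometry of $N$. We have $\partial V=0$.

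Choose a self-adjoint $K$-endomorphism $z$ of $T$ with the following two properties. At each real place, it has $e$ distinct real eigenvalues. Its characteristic polynomial is irreducible over $K_{w_0}$. These conditions are open. They are nonempty because hermitian forms are diagonalizable and $w_0\ne\bar w_0$. So $z$ exists by weak approximation.

Then $K'=K[z]$ is a CM field of degree $2d$, with a unique place $w$ above $w_0$. The space $T$ is a line over $K'$. Its form is $\mathrm{tr}_{K'^+/\mathbb Q}(cx\bar x)$, where $c$ is positive at exactly one real place.

For every $\ell$, choose by 2.4(1) an even unimodular lattice $\Lambda_\ell^0\subset V_\ell^0$ stable under $\gamma\oplus g$. Choose them so that almost all come from a fixed lattice of $V$. For $\ell\ne p$, put $\Lambda_\ell=\Lambda_\ell^0$. At $p$ we have
$$V\otimes\mathbb Q_p=V_p^0\perp(T_w\oplus T_{\bar w}),$$
and we put
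$$\Lambda_p=\Lambda_p^0\perp(\mathfrak a\oplus\mathfrak a^\vee).$$
Here $\mathfrak a\subset T_w$ is a lattice over the integers of $K'_w$, and $\mathfrak a^\vee\subset T_{\bar w}$ is its dual.

These lattices define an even unimodular lattice $\Lambda\subset V$ of signature $(3,19)$. It is therefore the K3 lattice.

(1) Under the hypotheses of part (ii), we can arrange that $\Lambda\cap N$ contains a vector of positive square prime to $p$.

To see this, we first find an eigenvector $x\in N\otimes\mathbb Q_p$ with $f(x)$ a unit. By 2.7(1), only $d=2,6,10$ with $e$ odd need attention. For $d=2,6$ we have added a copy of $E_8$. For $d=10$, the leading coefficient of $R$ is $|\gamma|_{\bar w_0}=q^{1/e}$, so
$$qL(\pm1)=R(\pm2)^e.$$
By hypothesis, one of the two lines of $N_0$ supplies $x$.

Since $p$ is odd, $\partial(\mathbb Q_px)=0$. The orthogonal of $x$ in $V_p^0$ therefore also has class zero, and we may choose $\Lambda_p^0$ to contain $x$. Approximate $x$ modulo $p$ in $\Lambda\cap N$, and add a large multiple of $p$ times a positive vector. This proves (1).

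### 2.9 A complex K3 surface

Choose $\iota:K'\to\mathbb C$ above the real place where $c>0$. Define a Hodge structure of K3 type on $\Lambda$ by taking the $\iota$-eigenline of $T\otimes\mathbb C$ as its $(2,0)$-part. The Hodge classes in $T$ form a proper $K'$-subspace, hence are zero.

By surjectivity of the period map ([H], chapter 7), there is a K3 surface $X$ with
$$H^2(X,\mathbb Z)=\Lambda,\qquad NS(X)=\Lambda\cap N.$$
It is projective, and it has complex multiplication by $K'$.

The isometry $g$ preserves $NS(X)$ and fixes a positive vector $x$. After changing the marking by a sign and by reflections, we may assume that $x$ is nef. The ample cone and its image under $g$ are two Weyl chambers whose closures contain $x$. So there is a product $\rho$ of reflections in $(-2)$-classes orthogonal to $x$ such that $\rho g$ preserves the ample cone.

The element $\rho$ preserves $\Lambda$ and is trivial on $T$. The element $\rho g$ fixes $x$, so it has finite order. Replace $g$ by $\rho g$. The stability properties in 2.8 still hold, and $g$ now fixes an ample class $\mathcal L$.

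### 2.10 Descent to a local field

We use the main theorem of complex multiplication for K3 surfaces ([R]; see also [V]). Let $\tau\in\mathrm{Aut}(\mathbb C/\iota K')$, and let $s$ be a finite idele of $K'$ with the same image in $\mathrm{Gal}(K'^{ab}/K')$. Let $\tau_*$ be the natural map from $H^2(X,\hat{\mathbb Z}(1))$ to $H^2(X^\tau,\hat{\mathbb Z}(1))$. The theorem provides a rational Hodge isometry $\eta$ between the transcendental parts such that

(1) $\tau_*=\eta\circ(s/\bar s)$ on $T\otimes\mathbb A_f$.

The opposite normalization of reciprocity replaces $s$ by $s^{-1}$, which has no effect on the argument.

Identify $\mathbb C$ with $\bar{\mathbb Q}_p$ so that $\iota$ induces $w$. Let $k$ be the unramified extension of $K'_w$ whose degree is the normalized valuation of $\gamma$ at $w$. Since
$$|\gamma|_w=|\gamma|_{w_0}^e=q^{-1},$$
the residue field of $k$ is $\mathbb F_q$.

Let $\tau$ belong to the Weil group $W_k$. Its image in $K_w'^\times$ is $s=\gamma^ju$, where $u$ is a unit and $j$ is, up to a fixed sign, the degree of $\tau$. Regard $s$ as an idele supported at $w$. Then $s/\bar s=\gamma^jb$, where $b$ has components $(u,\bar u^{-1})$ at $(w,\bar w)$ and $\gamma^{-j}$ elsewhere. By 2.8,
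$$\theta(\tau)=b\oplus g^{-j}$$
preserves $\Lambda\otimes\hat{\mathbb Z}$. The map $\theta$ is a continuous homomorphism on $W_k$.

The isometry $\tau_*\theta(\tau)^{-1}$ is integral. By (1), it equals $\eta\gamma^j$ on $T$ and $\tau_*g^j$ on $N$. It is therefore a rational Hodge isometry, and it sends $\mathcal L$ to an ample class. By the Torelli theorem, it comes from a unique isomorphism between $X$ and $X^\tau$.

We obtain a $\tau$-semilinear automorphism of $X$ acting on cohomology by $\theta(\tau)$. Automorphisms of a K3 surface act faithfully on cohomology. So these maps define an action of $W_k$ on $X$ that preserves $\mathcal L$.

This action is an effective descent datum. Choose a model of $(X,\mathcal L)$ over a finite extension $k_1$ of $k$, over which the finite group $\mathrm{Aut}(X,\mathcal L)$ is also defined. On $W_{k_1}$, our action differs from that of the model by a homomorphism to this finite group. The homomorphism is continuous, since both actions on cohomology are continuous. It is thus trivial on $W_{k_2}$ for some finite Galois extension $k_2/k$ containing $k_1$. Galois descent along $k_2/k$ gives a model $X_k$.

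For $\ell\ne p$, the element $\tau$ acts on $H^2(X_{\bar k},\mathbb Q_\ell(1))$ by $(\gamma\oplus g)^{-j}$. Hence

(2) this representation is unramified, and the eigenvalues of Frobenius are the roots of $L$, with their multiplicities, together with roots of unity.

### 2.11 End of the proof

In the situation of part (ii), the surface $X_k$ satisfies $(\star)$, by 2.8(1), 2.10(2) and 1.4(2). In part (iii), this is the hypothesis. By 1.4(1), it has a projective model whose special fibre $X_0$, over $\mathbb F_q$, is a K3 surface with at worst rational double points. Let $Y$ be the minimal resolution of $X_0$. It is a K3 surface over $\mathbb F_q$.

For $\ell\ne p$, the space $H^2(\bar X_0,\mathbb Q_\ell(1))$ embeds equivariantly in $H^2(\bar Y,\mathbb Q_\ell(1))$. The cokernel is spanned by exceptional curves, so Frobenius has finite order on it.

The same space maps equivariantly to $H^2(X_{\bar k},\mathbb Q_\ell(1))$ by specialization. After a finite extension, the model has a simultaneous resolution [A]. This identifies the two maps, equivariantly for an open subgroup of the Galois group. So specialization is also injective, and Frobenius has finite order on its cokernel.

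The three spaces therefore have the same Frobenius eigenvalues, with multiplicities, apart from roots of unity. By 2.10(2), $L_{tr}(Y)=L$. This proves parts (ii) and (iii). ∎
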